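# Filling surfaces in Banach spaces: Ricci flow and isotropic families of geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal constant in Gromov's filling inequality for surfaces up to a factor of 4, and for two-spheres up to a factor of 2.04. Every Lipschitz two-sphere in a Banach space bounds a ball whose volume is, up to an arbitrarily small error, at most $\sqrt2$ times that of the round hemisphere with the same boundary area. The ball is the space-time of a Ricci flow. For surfaces of arbitrary topology in injective Banach spaces we obtain a factor of 2.77. Here the proof rests on a variational principle, valid in every dimension, which shows that almost extremal metrics are covered isotropically by long shortest curves.

## 1. Introduction

### 1.1. Motivation

The theory of minimal discs developed by Lytchak and Wenger [LW17, LW18] is governed by one number, the constant in the quadratic isoperimetric inequality of the ambient space. It controls the Hölder exponent of a minimal disc and the area growth of the associated intrinsic disc. Their results on absolute minimal fillings use that injective spaces have constant $\frac1{2\pi}$, which is the constant of the round hemisphere. Creutz [Cre20] proved that this constant works in all Banach spaces.

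In higher dimensions the corresponding statement is Gromov's inequality [Gro83],
$$\operatorname{FillVol}(M)\le C_n\operatorname{vol}(M)^{\frac{n+1}{n}},$$
for closed Riemannian $n$-manifolds $M$. Further proofs and extensions are due to Wenger [Wen05, Wen08]. These arguments cut a cycle into pieces, fill the cuts by induction and cone off the pieces. They give constants that grow superexponentially with $n$. The optimal constant is unknown, see [Bru08, Section 5]. The natural candidate comes from the hemisphere, and for $n=2$ it equals
$$\gamma_{\rm hemi}=\frac{\pi^2}{(4\pi)^{3/2}}=\frac{\sqrt\pi}{8}\approx0.2216 .$$
To our knowledge, no bound close to this value was known even for two-spheres. We give two constructions that come close to it. Neither of them cuts the surface.

### 1.2. Main results

Area and volume are measured by the inscribed Riemannian volume, as in Gromov's definition of the filling volume. For a Lipschitz map $\varphi$ from a closed manifold into a Banach space, $\operatorname{Fill}(\varphi)$ is the infimum of the volumes of Lipschitz chains bounded by $\varphi$. Precise definitions are given in Section 2.

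**Theorem 1.1.** *Let $M$ be a closed connected surface, of any genus and orientable or not. Let $\varphi$ be a Lipschitz map from $M$ into an injective Banach space. Then*
$$\operatorname{Fill}(\varphi)\le\frac{\sqrt6}{4}\operatorname{Area}(\varphi)^{3/2}.$$
*In particular, $\operatorname{FillVol}(M,g)\le\frac{\sqrt6}4\operatorname{area}(g)^{3/2}$ for every Riemannian metric $g$ on $M$.*

For spheres we obtain a smaller constant, a filling by a ball, and no restriction on the Banach space.

**Theorem 1.2.** *Let $X$ be a Banach space, $\varphi\colon S^2\to X$ a Lipschitz map and $\varepsilon>0$. Then $\varphi$ has a Lipschitz extension $U$ to the closed unit ball of $\mathbb R^3$, with values in the closed convex hull of $\varphi(S^2)$, such that*
$$\operatorname{Vol}(U)\le\sqrt2\,\gamma_{\rm hemi}\operatorname{Area}(\varphi)^{3/2}+\varepsilon .$$

The same bound follows in every complete metric space with a contracting barycenter map, see Remark 3.2.

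Let $\gamma(M)$ denote the supremum of $\operatorname{FillVol}(M,g)/\operatorname{vol}(g)^{(n+1)/n}$ over all metrics $g$ on $M$. An elementary lower bound for the round sphere gives the following.

**Corollary 1.3.** *With the supremum taken over all closed connected surfaces,*
$$0.1537<\frac{9\pi^{5/2}}{1024}\le\gamma(S^2)\le\frac{\sqrt{2\pi}}8<0.3134,\qquad \sup_M\gamma(M)\le\frac{\sqrt6}4<0.6124 .$$

### 1.3. The space-time of a Ricci flow

Theorem 1.2 comes from the following statement, which holds in all dimensions.

**Theorem 1.4.** *Let $(g_t)_{t\in[0,T)}$ be a Ricci flow on a closed $n$-manifold $M$, with scalar curvature $R$. Equip $M\times(0,T)$ with the Riemannian metric*
$$G=g_t+\Big(R+\frac n{2t}\Big)dt^2 .$$
*Let $\varphi$ be a smooth $1$-Lipschitz map from $(M,g_0)$ to a Banach space. Then the solution of $\partial_tu=\Delta_{g_t}u$ with initial value $\varphi$ is $1$-Lipschitz with respect to $G$.*

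Applied to smoothed distance functions, this shows that $G$ contains no shortcuts between points of $(M,g_0)$. On $S^2$ the flow becomes extinct, so the space-time closes up to a ball. Its volume is then controlled by the Gauss–Bonnet formula.

The metric $G/t$ is the canonical expanding soliton metric of Cabezas-Rivas and Topping [CT12], with their large parameter set to zero. Theorem 1.4 is closely related to the monotonicity results for optimal transport of Topping [Top09] and Lott [Lot09]. It is also related to the Laplacian bound of Bamler and Zhang [BZ17, Lemma 3.1]. We give a short direct proof. The use of this space-time as a filling appears to be new.

### 1.4. Almost extremal metrics

Let $g$ be a continuous Riemannian metric on a closed connected $n$-manifold $M$. Let $\mathcal C$ be the compact space of all shortest curves, parametrized with constant speed on $[0,1]$. Constant curves are included. For a continuous symmetric $2$-tensor $h$, let $\|h\|$ be the supremum of its operator norm, and set
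$$I_h(c)=\int_ch(\dot c,\dot c)\,ds,$$
where $c$ is parametrized by arclength.

If $\operatorname{vol}(g)=1$, we call a probability measure $\nu$ on $\mathcal C$ *$(D,\eta)$-isotropic* if
$$\Big|\int_{\mathcal C}I_h\,d\nu-D\int_M\operatorname{tr}h\;d\mathrm{vol}\Big|\le\eta D\,\|h\|\qquad\text{for all }h.$$
Taking $h=g$ shows that the mean length of the curves is approximately $nD$. Put
$$\kappa_n=\frac{(n+1)^{(n+1)/2}}{2\,n^{n/2}}\le\frac12\sqrt{e(n+1)} .$$

**Theorem 1.5.** *Let $M$ be a closed connected $n$-manifold and $0<\eta<\gamma(M)$. Then $M$ carries a continuous metric of volume $1$ and a $(D,\eta)$-isotropic measure with*
$$D\ge\frac{n+1}{n\,\kappa_n}\,\big(\gamma(M)-\eta\big).$$

Families of geodesics of this kind occur for extremal systolic metrics in the work of Bavard [Bav92], Calabi [Cal96] and Headrick and Zwiebach [HZ20]. Theorem 1.5 carries this idea over to filling volumes. It needs neither an extremal metric nor a minimal filling.

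On a surface, two shortest curves cross transversally at most once. This bounds $D$ independently of the topology and yields Theorem 1.1.

### 1.5. What remains open

These results fall short of the exact constant. We do not decide whether $\gamma(S^2)=\gamma_{\rm hemi}$. In dimensions $n\ge3$, Theorem 1.5 reduces the growth of Gromov's constant to a question about geodesics which we cannot answer, see Section 7.

### 1.6. Structure of the paper

Section 2 contains definitions and a smoothing lemma. In Section 3 we prove Theorems 1.4 and 1.2. Section 4 contains the proof of Theorem 1.5. In Section 5 we count crossings of shortest curves on surfaces. Theorem 1.1 and Corollary 1.3 are deduced in Section 6. The last section contains an example and two questions.

## 2. Preliminaries

### 2.1. Volume

For a seminorm $s$ on $\mathbb R^k$ put
$$\mathbf J(s)=\inf\{\sqrt{\det q}\;:\;q\text{ a positive definite quadratic form with }s^2\le q\}.$$
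If $s$ is a norm, the infimum is attained by a unique form, which depends continuously on $s$. Its unit ball is the John ellipsoid.

A Lipschitz map $\varphi$ from a compact $k$-manifold to a metric space has a metric differential $\operatorname{md}\varphi_x$ at almost every point [Kir94]. We set
$$\operatorname{Vol}(\varphi)=\int\mathbf J(\operatorname{md}\varphi_x)\,dx,$$
computed in charts, and write Area if $k=2$. This is the largest definition of volume [Iva08].

Composition with an $L$-Lipschitz map multiplies the volume by at most $L^k$. If $(\operatorname{md}\varphi)^2\le G$ almost everywhere for a Riemannian metric $G$, then $\operatorname{Vol}(\varphi)\le\operatorname{vol}(G)$.

### 2.2. Filling volume

Let $M$ be a closed connected $n$-manifold. We use Lipschitz singular chains, with coefficients in $\mathbb Z$ if $M$ is orientable and in $\mathbb Z_2$ otherwise. The volume of a chain $\sum m_i\sigma_i$ is $\sum|m_i|\operatorname{Vol}(\sigma_i)$.

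For a Lipschitz map $\varphi$ from $M$ to a Banach space, $\operatorname{Fill}(\varphi)$ is the infimum of the volumes of chains whose boundary is the image of a fundamental cycle of $M$. The choice of the cycle is irrelevant, because $(n+1)$-chains in $M$ have volume zero. A Lipschitz homotopy $\Theta$ from $\varphi_0$ to $\varphi_1$ gives
$$\operatorname{Fill}(\varphi_0)\le\operatorname{Fill}(\varphi_1)+\operatorname{Vol}(\Theta).\tag{2.1}$$

For a continuous metric $g$ with distance $d_g$, let $\iota_g\colon M\to\ell^\infty(M)$ be the isometric embedding $x\mapsto d_g(x,\cdot)$. We put $\operatorname{FillVol}(M,g)=\operatorname{Fill}(\iota_g)$.

If $X$ is an injective Banach space and $\varphi\colon(M,g)\to X$ is $1$-Lipschitz, then $\varphi$ extends to a $1$-Lipschitz map on $\ell^\infty(M)$. Hence
$$\operatorname{Fill}(\varphi)\le\operatorname{FillVol}(M,g).\tag{2.2}$$
In the same way, $d_g\le\lambda d_{g'}$ implies $\operatorname{FillVol}(M,g)\le\lambda^{n+1}\operatorname{FillVol}(M,g')$. Therefore $\gamma(M)$ is the same for smooth and for continuous metrics.

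From Gromov's inequality we use only the following qualitative consequence.

**Theorem 2.1** ([Gro83]). *The number $\gamma(M)$ is finite.*

### 2.3. Smoothing

**Lemma 2.2.** *Let $\varphi$ be a Lipschitz map from a closed surface $M$ to a Banach space $X$, and let $\varepsilon>0$. Then there are a smooth metric $g$ on $M$ and a smooth $1$-Lipschitz map $\psi\colon(M,g)\to X$ such that*

1. *$\operatorname{area}(g)\le\operatorname{Area}(\varphi)+\varepsilon$;*
2. *$\psi$ takes values in the closed convex hull of $\varphi(M)$;*
3. *the linear homotopy from $\varphi$ to $\psi$ has volume at most $\varepsilon$.*

*Proof.* Embed $M$ in $\mathbb R^N$ and let $p$ be the nearest point projection from a tubular neighborhood onto $M$. For $\beta>0$, let $q_x$ be the John form of the norm $((\operatorname{md}\varphi_x)^2+\beta|\cdot|^2)^{1/2}$. Then $q$ is a bounded, uniformly positive, measurable metric with $(\operatorname{md}\varphi)^2\le q$. By dominated convergence, its area is less than $\operatorname{Area}(\varphi)+\varepsilon$ if $\beta$ is small.

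Let $\chi_\delta\ge0$ be a standard mollifier on $\mathbb R^N$. Let $\psi$ and $g$ be the restrictions to $M$ of $(\varphi\circ p)*\chi_\delta$ and $(p^*q)*\chi_\delta$. Then (2) holds, and Jensen's inequality gives $\|d\psi(v)\|^2\le g(v,v)$.

As $\delta\to0$, the metrics $g$ converge to $q$ boundedly and almost everywhere. This gives (1). The maps $\psi$ are uniformly Lipschitz and within distance $O(\delta)$ of $\varphi$, so the linear homotopy has volume $O(\delta)$. ∎

## 3. Fillings from the Ricci flow

### 3.1. The heat equation

Let $\partial_tg_t=-2\operatorname{Ric}$, and write $\Box=\partial_t-\Delta_{g_t}$ and $H=R+\frac n{2t}$.

We have $\Box R=2|\operatorname{Ric}|^2\ge\frac2nR^2$. Choose $c>0$ with $R\ge-\frac n{2c}$ at time $0$. The maximum principle gives $R\ge-\frac n{2(t+c)}$. Thus $H>0$, and $G$ is a Riemannian metric.

**Lemma 3.1.** *Let $f$ be a smooth function on $M\times[0,T)$ with $\Box f=0$, and put $z=\Delta f/H$. Then, for $t>0$,*
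$$\Box\Big(|\nabla f|^2+\frac{(\Delta f)^2}H\Big)=-2\Big|\nabla^2f-z\Big(\operatorname{Ric}+\frac{g_t}{2t}\Big)\Big|^2-2H|\nabla z|^2 .$$

*Proof.* The standard evolution equations along the Ricci flow are
$$\Box|\nabla f|^2=-2|\nabla^2f|^2,\qquad\Box\,\Delta f=2\langle\operatorname{Ric},\nabla^2f\rangle,\qquad\Box H=2|\operatorname{Ric}|^2-\frac n{2t^2}.$$
For smooth functions $a$ and $b>0$ one has
$$\Box\frac{a^2}b=\frac{2a}b\,\Box a-\frac{a^2}{b^2}\,\Box b-2b\,\Big|\nabla\frac ab\Big|^2 .$$
Hence the left side of the asserted identity equals
$$-2|\nabla^2f|^2+4z\langle\operatorname{Ric},\nabla^2f\rangle-2z^2|\operatorname{Ric}|^2+\frac{nz^2}{2t^2}-2H|\nabla z|^2 .$$
Expanding the square on the right side gives the same first three terms, together with
$$\frac{2z\,\Delta f}t-\frac{2z^2R}t-\frac{nz^2}{2t^2}.$$
Since $\Delta f=z(R+\frac n{2t})$, this expression equals $\frac{nz^2}{2t^2}$. ∎

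*Proof of Theorem 1.4.* The solution $u$ is obtained by integrating $\varphi$ against the heat kernel of the flow. This kernel is a probability density, so $u$ takes values in the closed convex hull of $\varphi(M)$.

Let $\lambda$ be a linear functional of norm at most $1$ and put $f=\lambda\circ u$. Then $\Box f=0$ and
$$|df|_G^2=|\nabla f|^2+\frac{(\partial_tf)^2}H=|\nabla f|^2+\frac{(\Delta f)^2}H .$$
Since $1/H=2t/(n+2tR)$, this function extends continuously to $t=0$, where it is at most $1$. Lemma 3.1 and the maximum principle give $|df|_G\le1$ everywhere. The claim follows from the Hahn–Banach theorem. ∎

### 3.2. Two-spheres

We use the theorem of Hamilton and Chow [Ham88, Cho91]. For a smooth metric of area $A$ on $S^2$, the Ricci flow exists on $[0,T)$ with $T=A/8\pi$. As $t\to T$, the metrics $g_t/2(T-t)$ converge smoothly to a metric of curvature $1$.

*Proof of Theorem 1.2.* By Lemma 2.2, we may assume that $\varphi$ is smooth and $1$-Lipschitz for a smooth metric $g_0$ of area $A$. It then suffices to find an extension of volume at most $\frac{\sqrt{2\pi}}8A^{3/2}$. The general case follows by attaching the linear homotopy along the boundary of the ball.

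Let $u$ be as in Theorem 1.4. For $x\in S^2$ and $0<\rho<1$ put
$$U(\rho x)=u\big(x,t(\rho)\big),\qquad t(\rho)=T(1-\rho^2)^2 .$$
By the theorem of Hamilton and Chow, there is a constant $C$ with
$$g_t\le C(T-t)\,g_0,\qquad H\le\frac C{t(T-t)} .$$
We have $T-t=T\rho^2(2-\rho^2)$ and $dt^2/(t(T-t))=16\,d\rho^2/(2-\rho^2)$. Thus $G$ is bounded above by a multiple of the Euclidean metric of the punctured ball. By Theorem 1.4, $U$ extends to a Lipschitz map on the closed ball. Its boundary values are $\varphi$, and $\operatorname{Vol}(U)\le\operatorname{vol}(G)$.

By the Gauss–Bonnet formula, $\int R\,dA_t=8\pi$. Hence $g_t$ has area $A_t=A-8\pi t=8\pi(T-t)$, and
$$\int_{S^2}H\,dA_t=8\pi+\frac{A_t}t=\frac At .$$
The Cauchy–Schwarz inequality now gives
$$\operatorname{vol}(G)=\int_0^T\!\!\int_{S^2}\sqrt H\,dA_t\,dt\le\sqrt{8\pi A}\int_0^T\sqrt{\frac{T-t}t}\,dt=\sqrt{8\pi A}\cdot\frac{\pi T}2=\frac{\sqrt{2\pi}}8A^{3/2}.\qquad∎$$

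**Remark 3.2.** Let $Y$ be a complete metric space, and let $\mathcal P_1(Y)$ be the space of Radon probability measures with finite first moment, with the $1$-Wasserstein distance. A contracting barycenter map is a $1$-Lipschitz map $\mathcal P_1(Y)\to Y$ that sends each Dirac measure $\delta_y$ to $y$.

By Kantorovich duality, $\mathcal P_1(Y)$ is isometric to a closed convex subset of a Banach space. Apply Theorem 1.2 to $x\mapsto\delta_{\varphi(x)}$ and compose with the barycenter map. This gives the same bound for Lipschitz spheres in $Y$.

## 4. Almost extremal metrics

In this section $M$ is a closed connected $n$-manifold and all metrics are continuous. We write $F(g)=\operatorname{FillVol}(M,g)$.

### 4.1. Additive errors

An additive loss in the distance function can be repaired by a thin collar.

**Lemma 4.1.** *Let $g,g'$ be metrics with $g'\le\lambda^2g$ and $d_{g'}\ge d_g-b$, where $\lambda\ge1$ and $b>0$. Then*
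$$F(g)\le F(g')+\kappa_n\lambda^n\,b\,\operatorname{vol}(g).$$

*Proof.* Define a $1$-Lipschitz map $\Psi\colon\ell^\infty(M)\to\ell^\infty(M)$ by
$$\Psi(w)(y)=\frac b2+\inf_{z\in M}\big(d_g(y,z)+\|w-\iota_{g'}(z)\|\big).$$
Let $w=\iota_{g'}(x)$. Taking $z=x$ shows that the infimum is at most $d_g(y,x)$. By assumption it is at least $d_g(y,x)-b$. Thus $\|\Psi\circ\iota_{g'}-\iota_g\|\le b/2$.

Let $\Theta\colon M\times[0,1]\to\ell^\infty(M)$ be the linear homotopy from $\iota_g$ to $\Psi\circ\iota_{g'}$. Its metric differential satisfies
$$\operatorname{md}\Theta(v,\tau)^2\le\Big(\lambda|v|_g+\frac b2|\tau|\Big)^2\le\frac{n+1}n\,\lambda^2|v|_g^2+(n+1)\frac{b^2}4\tau^2 .$$
The Riemannian metric on the right has volume $\kappa_n\lambda^nb\operatorname{vol}(g)$. Since $\operatorname{Fill}(\Psi\circ\iota_{g'})\le F(g')$, the claim follows from (2.1). ∎

### 4.2. Variation of distances

**Lemma 4.2.** *Let $h$ be a continuous symmetric $2$-tensor and $g_\varepsilon=g-2\varepsilon h$. Then $I_h$ is continuous on $\mathcal C$. As $\varepsilon\downarrow0$, uniformly on $M\times M$,*
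$$d_{g_\varepsilon}\ge d_g-\varepsilon\max_{\mathcal C}I_h-o(\varepsilon).$$

*Proof.* Let $c_k\colon[0,1]\to M$ be curves of constant $g$-speed converging uniformly to $c\in\mathcal C$, and assume that their $g$-lengths satisfy $\ell(c_k)\to\ell(c)$. The velocities converge weakly in $L^2$ and the energies converge. Hence the velocities converge strongly in $L^2$.

It follows that $I_h(c_k)\to I_h(c)$. If $\ell(c)=0$, this is immediate from $|I_h|\le\|h\|\,\ell$. In particular, $I_h$ is continuous on $\mathcal C$.

Put $a=\max_{\mathcal C}I_h$ and suppose that the second claim fails. Then there are $\beta>0$, numbers $\varepsilon_k\to0$, and $g_{\varepsilon_k}$-shortest curves $c_k$ from $x_k$ to $y_k$ with
$$\ell(c_k)-\varepsilon_kI_h(c_k)+O(\varepsilon_k^2)=d_{g_{\varepsilon_k}}(x_k,y_k)\le d_g(x_k,y_k)-\varepsilon_k(a+\beta).$$
Since $\ell(c_k)\ge d_g(x_k,y_k)$, we obtain $\liminf I_h(c_k)\ge a+\beta$ and $\ell(c_k)-d_g(x_k,y_k)\to0$.

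Parametrize $c_k$ with constant $g$-speed. A subsequence converges uniformly, and in length, to some $c\in\mathcal C$. By the first paragraph, $I_h(c)\ge a+\beta$. This is a contradiction. ∎

### 4.3. Proof of Theorem 1.5

The continuous metrics on $M$ form a complete metric space with the distance
$$\varrho(g,g')=\frac12\sup_{v\ne0}\Big|\log\frac{g'(v,v)}{g(v,v)}\Big| .$$
Since $\gamma(M)>0$ and any two metrics are biLipschitz equivalent, $F$ is positive. The function
$$\Phi(g)=\log F(g)-\frac{n+1}n\log\operatorname{vol}(g)$$
is Lipschitz with respect to $\varrho$ and invariant under scaling. It is bounded above by Theorem 2.1.

Ekeland's variational principle [Eke74] provides a metric $g$, which we scale to volume $1$, such that
$$F(g)\ge\gamma(M)-\eta,\qquad\Phi(g')\le\Phi(g)+\eta\,\varrho(g,g')\quad\text{for all }g'.\tag{4.1}$$
Put
$$D=\frac{(n+1)F(g)}{n\,\kappa_n}.$$

Fix $h$, let $g_\varepsilon=g-2\varepsilon h$, and let $a=\max_{\mathcal C}I_h$. We have $a\ge0$ because $\mathcal C$ contains the constant curves. Lemmas 4.1 and 4.2 give
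$$F(g_\varepsilon)\ge F(g)-\varepsilon\kappa_na-o(\varepsilon).$$
Moreover,
$$\operatorname{vol}(g_\varepsilon)=1-\varepsilon\int\operatorname{tr}h+O(\varepsilon^2),\qquad\varrho(g,g_\varepsilon)=\varepsilon\|h\|+O(\varepsilon^2).$$
Inserting these into (4.1) and letting $\varepsilon\to0$, we find
$$\frac{n+1}n\int\operatorname{tr}h-\frac{\kappa_na}{F(g)}\le\eta\|h\| .$$
Multiply by $F(g)/\kappa_n$, which is at most $D$. For all $h$ with $\|h\|\le1$ we obtain
$$\min_\nu\Big(D\int\operatorname{tr}h-\int I_h\,d\nu\Big)\le\eta D,$$
where $\nu$ ranges over the probability measures on $\mathcal C$.

The expression in brackets is affine and continuous in each of $h$ and $\nu$. The set of measures is convex and weakly compact. By the minimax theorem [Sio58], a single $\nu$ satisfies the inequality for all $h$ with $\|h\|\le1$. Applying it to $\pm h$ shows that $\nu$ is $(D,\eta)$-isotropic. ∎

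## 5. Crossings of shortest curves

Let $g$ be a continuous metric on a closed surface $M$, and let $\nu$ be a probability measure on $\mathcal C$. The functional $h\mapsto\int I_h\,d\nu$ is a measure on $M$ with values in positive semidefinite symmetric tensors. Write its absolutely continuous part as $S\,dA$, and regard $S(x)$ as a symmetric endomorphism of $T_xM$.

**Proposition 5.1.** *In this situation, $\displaystyle2\int_M\det S\,dA\le1$.*

The idea is that $2\det S$ is the density of crossings of two independent $\nu$-random curves, each crossing weighted by the sine of its angle. Two shortest curves cross transversally at most once, so the total is at most $1$. Since the metric is only continuous, we count near-crossings instead.

*Proof.* Parametrize all curves by arclength. Let $\mu$ be the image on $M$ of the measure $ds\,d\nu(c)$ under $(c,s)\mapsto c(s)$.

Fix $m>0$. Let $B$ be the Borel set obtained by removing from $M$ a null set carrying the singular part of $\mu$, together with the points where the density of $\mu$ exceeds $m$. It suffices to prove the inequality for the integral over $B$.

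Fix $0<\delta<1$ and put $K=100/\delta^2$. Let $\theta>0$ be small in terms of $\delta$. Choose finitely many disjoint open sets $U_i$ covering $M$ up to a null set, each identified by a chart with a subset of $\mathbb R^2$ on which
$$(1+\theta)^{-1}|v|\le|v|_g\le(1+\theta)|v| .$$
Below, $|\cdot|$, $\wedge$ and $dx$ refer to these charts.

For $\tau>0$, call $(c,s)$ *good* if the following hold:

- $c(s)\in B\cap U_i$ for some $i$, and $U_i$ contains the Euclidean disc of radius $10\tau$ about $c(s)$;
- $[s-\tau,s+\tau]\subset[0,\ell(c)]$, and $\dot c(s)$ exists and has $g$-norm $1$;
- $|c(s+\sigma)-c(s)-\sigma\dot c(s)|\le\theta|\sigma|$ for all $|\sigma|\le\tau$.

As $\tau\to0$, the good pairs exhaust almost all pairs with $c(s)\in B$.

For $0<r<\tau/2K$, a *near-crossing* of $c$ and $c'$ is a pair $(s,t)$ such that $(c,s)$ and $(c',t)$ are good, the two points lie in the same $U_i$, and
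$$|c(s)-c'(t)|<r,\qquad|\dot c(s)\wedge\dot c'(t)|\ge\delta .$$
Put
$$X_r(c,c')=\frac1{\pi r^2}\iint_{\text{near-crossings}}|\dot c(s)\wedge\dot c'(t)|^2\,ds\,dt .$$

**Step 1. Any two near-crossings $(s_1,t_1)$ and $(s_2,t_2)$ satisfy $|t_1-t_2|\le Kr$ and $|s_1-s_2|\le2Kr$.**

Both curves are shortest, and $d_g(c(s_j),c'(t_j))\le2r$ for $j=1,2$. Hence $|s_1-s_2|$ and $|t_1-t_2|$ differ by at most $4r$. It is therefore enough to prove the first inequality.

Suppose that it fails. Reversing the curves if necessary, we may assume that $s_1\le s_2$ and $t_2-t_1>\sigma:=Kr$. Let $v=\dot c(s_1)$ and $w=\dot c'(t_1)$.

Euclidean unit vectors with $|v\wedge w|\ge\delta$ satisfy $|v+w|\le2-\delta^2/4$. So, for small $\theta$, the straight segment in the chart gives
$$d_g\big(c(s_1-\sigma),c'(t_1+\sigma)\big)\le2\sigma-\frac{\delta^2\sigma}8+2r .$$
Continue along $c'$ to $c'(t_2)$ and from there to $c(s_2)$. Since $c$ is shortest,
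$$s_2-s_1+\sigma\le\Big(2\sigma-\frac{\delta^2\sigma}8+2r\Big)+(t_2-t_1-\sigma)+2r\le s_2-s_1+\sigma-\frac{\delta^2\sigma}8+8r .$$
This is impossible, because $\delta^2\sigma/8>8r$.

**Step 2. We have $X_r(c,c')\le1+\omega(\theta)$, where $\omega$ depends only on $\delta$ and $\omega(\theta)\to0$ as $\theta\to0$.**

We may assume that there is a near-crossing $(s_0,t_0)$. Let $v,w$ be the velocities there. By Step 1 and the definition of good pairs, every near-crossing $(s,t)$ satisfies
$$|c(s_0)-c'(t_0)+(s-s_0)v-(t-t_0)w|\le(1+4K\theta)\,r .$$
Thus the set of near-crossings has measure at most $\pi r^2(1+4K\theta)^2/|v\wedge w|$.

If $s\ne s_0$, both $\dot c(s)$ and $v$ are within $\theta$ of the difference quotient of $c$ between $s_0$ and $s$. Hence $|\dot c(s)-v|\le2\theta$, and likewise $|\dot c'(t)-w|\le2\theta$. The integrand of $X_r$ is therefore at most $|v\wedge w|^2(1+O(\theta/\delta))$. Since $|v\wedge w|\le(1+\theta)^2$, the claim follows.

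**Step 3. Integration.**

Restrict $ds\,d\nu$ to the good pairs and push it forward to $M$. The resulting measure has a density $\rho_\tau\le2m$ with respect to $dx$. Weighting it by $\dot c\otimes\dot c$ gives a bounded matrix density $S_\tau$.

The bilinear form
$$Q(P,P')=P_{11}P'_{22}+P_{22}P'_{11}-2P_{12}P'_{12}$$
satisfies $Q(v\otimes v,w\otimes w)=|v\wedge w|^2$ and $Q(P,P)=2\det P$. The pairs excluded by the condition $|\dot c\wedge\dot c'|\ge\delta$ have integrand less than $\delta^2$. Hence
$$\iint X_r\,d\nu\,d\nu\ge\sum_i\frac1{\pi r^2}\iint_{\substack{x,y\in U_i\\|x-y|<r}}\Big(Q\big(S_\tau(x),S_\tau(y)\big)-\delta^2\rho_\tau(x)\rho_\tau(y)\Big)\,dx\,dy .$$
By Step 2, the left side is at most $1+\omega(\theta)$. All densities are bounded, so letting $r\to0$ gives
$$\sum_i\int_{U_i}\big(2\det S_\tau-\delta^2\rho_\tau^2\big)\,dx\le1+\omega(\theta).$$
As $\tau\to0$, the matrices $S_\tau$ increase to the chart density of $\mathbf 1_BS\,dA$. The chart metric agrees with $g$ up to a factor $1+O(\theta)$. Letting $\tau\to0$ and then $\theta\to0$, we obtain
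$$2\int_B\det S\,dA\le1+4\delta^2m^2\operatorname{area}(g).$$
Finally let $\delta\to0$ and then $m\to\infty$. ∎

## 6. Proofs of the main results

### 6.1. Surfaces of arbitrary topology

*Proof of Theorem 1.1.* By Lemma 2.2, (2.1) and (2.2), it suffices to show that $\gamma(M)\le\sqrt6/4$. We may assume $\gamma(M)>0$.

Let $0<\eta<\min\{1,\gamma(M)\}$, and let $g$, $\nu$ and $D$ be given by Theorem 1.5. Since $\kappa_2=3\sqrt3/4$, we have
$$D\ge\frac2{\sqrt3}\big(\gamma(M)-\eta\big).$$

Let $S$ be as in Section 5. Isotropy says that the tensor measure defined by $\nu$ differs from $D\cdot\mathrm{Id}\,dA$ by at most $\eta D$ in total variation, measured in the trace norm $|\cdot|_1$. The same bound then holds for the absolutely continuous part. Thus $e=|S-D\cdot\mathrm{Id}|_1$ satisfies $\int e\,dA\le\eta D$.

Both eigenvalues of $S$ are at least $(D-e)_+$. The area of $g$ is $1$, so Jensen's inequality and Proposition 5.1 give
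$$2D^2(1-\eta)^2\le2\int_M\det S\,dA\le1 .$$
Letting $\eta\to0$, we conclude that
$$\gamma(M)\le\frac{\sqrt3}2\cdot\frac1{\sqrt2}=\frac{\sqrt6}4.\qquad∎$$

### 6.2. A lower bound

The next argument is a standard one. It projects distance functions onto their first harmonics, in the spirit of [Gro83]. For the circle, compare [CLZ26] and [Züs26].

**Proposition 6.1.** *The round unit sphere satisfies $\operatorname{FillVol}(S^2)\ge9\pi^4/128$.*

*Proof.* Let $d$ be the round distance and $\sigma$ the uniform probability measure on $S^2$. For $w\in\ell^\infty(S^2)$ put $\hat w(s)=\inf_z(w(z)+d(z,s))$. The map $w\mapsto\hat w$ is a $1$-Lipschitz retraction onto the set of $1$-Lipschitz functions. Define
$$P(w)=-3\int_{S^2}\hat w(s)\,s\;d\sigma(s)\in\mathbb R^3 .$$

Let $\alpha$ be a Lipschitz $3$-simplex in $\ell^\infty(S^2)$. For almost every $x$, the function $\widehat{\alpha(\cdot)}(s)$ has a differential $\xi_s$ at $x$ for almost every $s$, and $|\xi_s|\le\operatorname{md}\alpha_x$.

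Let $q\ge(\operatorname{md}\alpha_x)^2$ be a positive definite form with orthonormal basis $e_1,e_2,e_3$. Then $\sum_i\xi_s(e_i)^2\le1$. The functions $\sqrt3\,s_j$ are orthonormal in $L^2(\sigma)$, so Bessel's inequality gives
$$\sum_i|d(P\circ\alpha)_x(e_i)|^2\le3 .$$
Hence the Jacobian of $P\circ\alpha$ with respect to $q$ is at most $1$. Thus $P$ does not increase the volume of $3$-chains.

For $y\in S^2$ we compute
$$P(d(y,\cdot))=\Big(\frac32\int_{-1}^1z\arcsin z\,dz\Big)\,y=\frac{3\pi}8\,y .$$
So the image under $P$ of any filling covers the ball of radius $3\pi/8$. This ball has volume $9\pi^4/128$. ∎

Corollary 1.3 follows from Proposition 6.1, after dividing by $(4\pi)^{3/2}$, together with Theorems 1.1 and 1.2.

## 7. An example and questions

**Example 7.1.** For the round unit $n$-sphere with $n\ge2$, put $t=\frac{\sin^2r}{2(n-1)}$. Then $g_t=\cos^2r\cdot g_0$ and $H=\frac n{2t\cos^2r}$, so
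$$G=\cos^2r\cdot g_0+\frac n{n-1}\,dr^2,\qquad0<r<\frac\pi2 .$$
This is the hemisphere, stretched in the radial direction by the factor $\sqrt{n/(n-1)}$. For $n=2$, the volume estimate in the proof of Theorem 1.2 is thus an equality on the round sphere. The factor $\sqrt2$ comes entirely from this stretching.

Gromov conjectured that the hemisphere is a minimal filling of the round sphere [Gro83]. The following question asks for the complementary upper bound.

**Question 7.2.** Does Theorem 1.2 hold without the factor $\sqrt2$? Does Theorem 1.1 hold with the constant $\gamma_{\rm hemi}$?

The round $n$-sphere of volume $1$ has diameter of order $\sqrt n$. Proposition 5.1 says that, on surfaces, isotropic families of shortest curves cannot be much longer than on the round sphere of the same area.

**Question 7.3.** Is there an absolute constant $C$ such that, for every $n$ and all sufficiently small $\eta$, every $(D,\eta)$-isotropic measure on a closed $n$-manifold of volume $1$ satisfies $nD\le C\sqrt n$?

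By Theorem 1.5, a positive answer would give Gromov's inequality with the constant $C\sqrt e/2$ in all dimensions.
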